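\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}\newcommand{\BE}{\mathbb{E}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}\newcommand{\DD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}\newcommand{\CL}{\mathcal{L}}
\newcommand{\CS}{\mathcal{S}}\newcommand{\CW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\be}{\mathbf{e}}\newcommand{\bw}{\mathbf{w}}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\End}{\mathrm{End}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}}\newcommand{\vol}{\mathrm{vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
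\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The $\mu$-invariant in almost all split prime $\BZ_2$-extensions]{Vanishing of Iwasawa's $\mu$-invariant for an arbitrary number field along almost all split prime $\BZ_2$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an imaginary quadratic field $K$ in which $2$ splits, let $K_\infty$ be the $\BZ_2$-extension of $K$ ramified only at a chosen prime above $2$. Let $F$ be any number field. We prove that the $\mu$-invariant of $FK_\infty/FK$ is zero for all $K$ outside a set of density zero. There is no hypothesis on the Galois group, the ramification or the class number of $F$. As a consequence, every finitely ramified $2$-adic representation of the absolute Galois group of $F$ satisfies the weak Leopoldt conjecture over $FK_\infty$ for almost all $K$, and its fine Selmer group there is cofinitely generated over $\BZ_2$. The proof uses no $p$-adic $L$-function. It is a dihedral variant of Smith's method for Selmer groups of quadratic twists.
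\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be an imaginary quadratic field in which $2$ splits, and let $\fp$ be one of its primes above $2$. The \emph{split prime $\BZ_2$-extension} $K_\infty/K$ is the only $\BZ_2$-extension of $K$ in which no prime other than $\fp$ ramifies. Given a number field $F$, put
$$
F_\infty=FK_\infty .
$$
Iwasawa showed that the class number of the $n$-th layer of $F_\infty/FK$ has $2$-adic valuation $\mu 2^n+\lambda n+\nu$ for large $n$. The invariant $\mu=\mu(F_\infty/FK)$ is zero exactly when the maximal unramified abelian pro-$2$ extension of $F_\infty$ has a Galois group which is finitely generated over $\BZ_2$. He conjectured that $\mu=0$ for cyclotomic towers, and found other towers with $\mu>0$ by using primes which split completely \cite{Iw}. No finite prime splits completely in $K_\infty$, and the analogue of his conjecture predicts that $\mu(F_\infty/FK)=0$ for all $F$ and $K$.

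We say that a statement holds for \emph{almost all} $K$ if it fails for only $o(X)$ of the fields with discriminant at most $X$ in absolute value. The fields in which $2$ splits have positive density. Our main result is the following.

\begin{thm}\label{thm1.1}
Let $F$ be any number field. Then $\mu(F_\infty/FK)=0$ for almost all imaginary quadratic fields $K$ in which $2$ splits, and for both choices of $\fp$.
\end{thm}

\noindent Since $F$ is arbitrary, we obtain information about arbitrary Galois representations. If $\Sigma$ is a finite set of places of $\BQ$ containing $2$ and $\infty$, and $E/\BQ$ is algebraic, let $G_{E,\Sigma}$ be the Galois group of the maximal extension of $E$ unramified outside $\Sigma$. The \emph{fine Selmer group} of a $G_{E,\Sigma}$-module $N$ is
$$
R(E,N)=\Ker\Big(H^1(G_{E,\Sigma},N)\to\prod_{v\mid\Sigma}H^1(E_v,N)\Big).
$$

\begin{cor}\label{cor1.2}
Let $F$ be any number field, and let $\CW$ be a discrete $G_{F,\Sigma}$-module isomorphic to $(\BQ_2/\BZ_2)^r$ as a group. For almost all $K$ in which $2$ splits, we have $H^2(G_{F_\infty,\Sigma},\CW)=0$, and the Pontrjagin dual of $R(F_\infty,\CW)$ is finitely generated over $\BZ_2$.
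\end{cor}

\noindent The first assertion is the weak Leopoldt conjecture for $\CW$. When $\CW$ is the $2$-power torsion of an abelian variety, the second is the split prime analogue of Conjecture A of Coates and Sujatha \cite{CS}. We deduce Theorem \ref{thm1.1} from a statement which treats uncountably many towers over each $K$ at once, and in which $2$ need not split.

\begin{thm}\label{thm1.3}
Let $F$ be any number field, with discriminant $d_F$. Almost all imaginary quadratic fields $K$ have the following property. If $K'_\infty$ is any $\BZ_2$-extension of $K$ which does not contain $\sqrt2$, and in which no prime dividing $2d_F$ splits completely, then $\mu(FK'_\infty/FK)=0$ if and only if $\mu(K'_\infty/K)=0$.
\end{thm}

The earlier general results on split prime towers start from abelian extensions of $K$. They are due to Gillard \cite{Gi} and Schneps \cite{Sch} for $p\geq5$, and to Oukhaba and Vigui\'e \cite{OV}, Choi, Kezuka and Li \cite{CKL}, and Cri\c{s}an and M\"uller \cite{CM} in cases including $p=2$. They rest on elliptic units and on variants of Sinnott's proof \cite{Si} of the theorem of Ferrero and Washington. Nakayama's lemma extends them to Galois $p$-extensions of such fields, as in \cite[Corollary 1.2]{CKL}, but for $p=2$ this does not reach even a general cubic extension of $K$. A proof of the $p$-adic Schanuel conjecture has recently been announced by OpenAI (see the introduction of \cite{Bl}). It would settle the Leopoldt conjectures for units, but it does not address $\mu$-invariants, and we do not use it.

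Our results fall short of the full conjecture, since they say nothing about an individual $K$ or about odd primes. Moreover, in the abelian case the papers just cited control the larger Iwasawa module in which ramification at $\fp$ is allowed, and our method does not.

Here is the idea of the proof. When it is induced to $\BQ$ and reduced modulo $2$, the universal character of the tower becomes a twisted dihedral representation over $\BF_2[[T]]$, on which the primes ramified in $K$ act by matrices congruent to $1$ modulo $T$. Its cocycles modulo $T^j$ therefore behave like polynomials of degree $j$ in these primes. We show that the obstruction to lifting a cocycle one step further is sufficiently random. The strategy of summing over cubes of discriminants, so as to reach a quantity governed by a Frobenius element, is Smith's \cite{Sm1}, \cite{Sm2}, and so is the decomposition into boxes in \S3. His theorems concern the twists of a fixed module, whereas our module depends on $K$ through its anticyclotomic tower. We therefore prove a separate equidistribution result in \S4, using the completion of cubes in the manner of Host and Kra \cite{HK} and the box norms of Gowers \cite{Go}. Lemma \ref{lem5.3} quotes two theorems which depend on the classification of finite simple groups.

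\section{Construction of the Selmer groups}

Write $G$ for the absolute Galois group of $\BQ$, and $G_S=G_{\BQ,S}$. Put $\Omega=\BF_2[[T]]$ and $k=\BF_2((T))$. For a homomorphism $\kappa:G_K\to\BZ_2$, let $k(\kappa)$ be $k$ with $g$ acting by $(1+T)^{\kappa(g)}$. Sections 2 to 5 are devoted to the following theorem.

\begin{thm}\label{thm2.1}
Let $M$ be a non-trivial irreducible finite $\BF_2[G_\Sigma]$-module. For almost all imaginary quadratic fields $K$, we have $R(K,M\otimes k(\kappa))=0$ for every surjection $\kappa:G_K\to\BZ_2$ whose $\BZ_2$-extension does not contain $\sqrt2$.
\end{thm}

We fix $M$ and $\Sigma$, and write $d=\dim M$ and $M^*$ for the dual of $M$. Implied constants may depend on $M$ and $\Sigma$. Write $K=\BQ(\sqrt{-n})$ with $n$ squarefree, and let $S$ consist of $\Sigma$ and the primes dividing $n$. For an odd prime $w$, let $\tau_w$ and $\phi_w$ be a generator of tame inertia and a Frobenius element in a decomposition group $G_w\subset G$.

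On $W=\Omega\be_0\oplus\Omega\be_1$ consider the involutions
$$
s_0=\begin{pmatrix}1&T\\0&1\end{pmatrix},\qquad s_1=\begin{pmatrix}1&0\\T/(1+T)&1\end{pmatrix}.
$$
Their product $\rho$ has eigenvalues $(1+T)^{\pm1}$. Thus they topologically generate a group $\DD_0\cong\BZ_2\rtimes\{\pm1\}$. Put $\DD=(1+T)^{\BZ_2}\times\DD_0$. This group acts trivially on $W/T$. A \emph{reflection of type $t$} is a conjugate $s$ of $s_t$. It satisfies
\begin{equation}\label{2.1}
(s-1)W=TW^s,\qquad s\equiv1+TE_t \bmod T^2,
\end{equation}
where $E_t\be_{1-t}=\be_t$ and $E_t\be_t=0$. Let $\chi_t$ be the quadratic character of $\DD$ which is trivial on the scalars and on $s_{1-t}$. An element which commutes with a reflection of type $t$ lies in the kernel of $\chi_{1-t}$.

\begin{lem}\label{lem2.2}
Suppose that $n$ has a prime factor congruent to $\pm3$ modulo $8$, and let $\kappa$ be as in Theorem \ref{thm2.1}. After multiplying $\kappa$ by a unit, there is a homomorphism $\Theta:G_S\to\DD$ for which $W\otimes k\cong\Ind_K^\BQ k(\kappa)$. It projects onto $\DD_0$, and it sends complex conjugation, and $\tau_w$ for every odd $w\mid n$, to reflections.
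\end{lem}

\begin{proof}
Let $\kappa_+$ and $\kappa_-$ be surjections defining the cyclotomic and anticyclotomic $\BZ_2$-extensions of $K$. The latter gives a surjection $\delta:G_S\to\DD_0$ which equals $\rho^{\kappa_-}$ on $G_K$. If $\kappa_+\equiv\kappa_-\bmod 2$, then $\chi_0\delta$ and $\chi_1\delta$ are the characters of $\BQ(\sqrt2)$ and $\BQ(\sqrt{-2n})$ in some order. As $\delta(\phi_w)$ commutes with $\delta(\tau_w)$, every odd $w\mid n$ would then split in $\BQ(\sqrt2)$. Hence $\kappa_+,\kappa_-$ is a basis of $\Hom(G_K,\BZ_2)$. The hypothesis on $\kappa$ lets us assume that $\kappa=a\kappa_++\kappa_-$. Extend $\kappa_+$ to $G$, and take $\Theta=(1+T)^{a\kappa_+}\delta$.
\end{proof}

Multiplying $\kappa$ by a unit amounts to an automorphism of $k$, so it does not affect Theorem \ref{thm2.1}.

We shall work with finite approximations to $\Theta$. Let $J$ be a large power of $2$, and put $\overline\DD=\DD/\langle(1+T)^{4J},\rho^{4J}\rangle$. Reflections, types and the characters $\chi_t$ make sense in $\overline\DD$, with the same property as above. Put $V=M\otimes W$ and $V_j=V/T^j$. A \emph{frame} for $n$ consists of the following data.
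\begin{itemize}
\item A homomorphism $\theta:G_S\to\overline\DD$ which projects onto the dihedral factor, and sends complex conjugation and $\tau_w$, for all $w\in S\setminus\Sigma$, to reflections. It makes $V_{2J}$ a $G_S$-module. The \emph{type} of $w$ is that of $\theta(\tau_w)$.
\item For each $v\in\Sigma$, a module of cocycles $\CL_v\subset Z^1(G_v,V_J)$ of the following form. For some homomorphism $G_v\to\DD$ which agrees with $\theta$ modulo $\langle(1+T)^{2J},\rho^{2J}\rangle$, it is the reduction of the module of those cocycles in $V$ whose class is $\Omega$-torsion.
\end{itemize}

\begin{lem}\label{lem2.3}
There are at most $J^{O(1)}$ possibilities for each $\CL_v$.
\end{lem}

\begin{proof}
Evaluate cocycles on finitely many topological generators $g_i$ of $G_v$. The module to be reduced is the saturation of the image of $(g_i-1)_i$. Put $\beta=1+T$. If $g\in\DD$, then each entry of $T^2g$ is a sum of $O(1)$ powers $\beta^c$ with $c\in\BZ_2$. So our module has a vector of Pl\"ucker coordinates whose entries are sums of this kind. Its reduction is determined by the $J$ consecutive coefficients of this vector which begin with the first non-zero one. Write $\beta^c=\beta^{c'}(1+T^J)^{c''}$ with $0\leq c'<J$. Then each block of coefficients of $\sum\beta^c$, from $T^{iJ}$ to $T^{iJ+J-1}$, is a subsum of $\sum\beta^{c'}$. This leaves $J^{O(1)}$ possibilities for two adjacent blocks, and $J$ for the starting point.
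\end{proof}

For $w\in S\setminus\Sigma$, let $\CL_w$ be the reduction modulo $T^J$ of
$$
\{z\in Z^1(G_w,V_{2J}): z(\tau_w^2)=0\}.
$$
For $v\in S$ and $j\leq J$, let $\CL_{v,j}$ be the reduction of $\CL_v$ modulo $T^j$. Let $V^*=M^*\otimes W$, with the scalar part of $\theta$ inverted. The determinant on $W$, followed by the coefficient of $T^{j-1}$, identifies $V_j^*$ with the Cartier dual of $V_j$. Let $\CL^*_{v,j}$ consist of the cocycles orthogonal to $\CL_{v,j}$ under the local Tate pairing $\langle\ ,\ \rangle_v$.

\begin{lem}\label{lem2.4}
Let $w\in S\setminus\Sigma$ have type $t$.
\begin{enumerate}
\item $\CL_w$ is the reduction of a saturated module of cocycles of rank $2d$, and $\CL^*_{w,j}$ is obtained from $V^*$ in the same way as $\CL_{w,j}$ is from $V$.
\item If $z\in\CL_{w,1}$, then $z(\tau_w)\in M^{\phi_w}\otimes\be_t$. If moreover $z(\tau_w)=0$, then the $\be_{1-t}$-component of $z$ is a coboundary.
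\end{enumerate}
\end{lem}

\begin{proof}
The centralizer of a reflection in $\overline\DD$ is generated by that reflection, the scalars and $\rho^{2J}$. So the action of $G_w$ on $W/T^{2J}$ lifts to $W$ in such a way that $\tau=\tau_w$ is a reflection, and $\phi=\phi_w$ commutes with $\tau$ and has non-trivial scalar part. Cocycles with $z(\tau^2)=0$ correspond to pairs $(u,f)=(z(\tau),z(\phi))$ with
\begin{equation}\label{2.2}
(\tau-1)u=0,\qquad(\phi-1)u=(\tau-1)f .
\end{equation}
By \eqref{2.1}, a solution modulo $T^{2J}$ is congruent modulo $T^{2J-2}$ to an exact solution. The exact solutions form a saturated module of rank $2d$. The coboundaries also have rank $2d$, because $\phi-1$ is injective on $V$. So the exact solutions have torsion classes, and they pair to zero with those for $V^*$ in the torsion-free module $H^2(G_w,\Omega)$. The image of $\CL_{w,j}$ in cohomology has order $|H^0(G_w,V_j)|$, and likewise for $V^*$. The local Euler characteristic formula now gives (1). For (2), reduce \eqref{2.2} modulo $T$, remembering that $u\in V^\tau$. If $u=Tu'$, then $(\phi-1)u'\equiv E_tf\bmod T$.
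\end{proof}

Each $\CL_v$ comes from a saturated module and contains the coboundaries. Hence, for $i\leq j$, a cocycle $z$ lies in $\CL_{v,i}$ if and only if $T^{j-i}z$ lies in $\CL_{v,j}$. (The conditions are cartesian in the sense of \cite{MR}.) Duality interchanges this property with the surjectivity of $\CL_{v,j}\to\CL_{v,i}$, so both properties hold for $\CL^*$ as well.

Let $\CS_j$ be the group of cocycles in $Z^1(G_S,V_j)$ whose restriction lies in $\CL_{v,j}$ for every $v\in S$. Let $U_j$ be its image in $H^1(G_S,V_1)$, and define $\CS^*_j$ and $U_j^*$ similarly. Thus $U_1\supset U_2\supset\dots\supset U_J$.

\begin{lem}\label{lem2.5}
The difference $\dim U_j^*-\dim U_j$ is independent of $j$, and it lies between $d$ and $2d|\Sigma|$.
\end{lem}

\begin{proof}
Since $V_1^G=0$ and the conditions are cartesian, the image of $\CS_j$ in $H^1(G_S,V_j)$ has order $|U_1|\cdots|U_j|$. The same holds for the duals. By the Greenberg--Wiles formula \cite[8.7.9]{NSW}, the ratio of the two orders is $\prod_{v\in S}|\CL_{v,j}|/|V_j|$. Now $\CL_v$ is free over $\Omega/T^J$. Its rank is $2d$ for $v\notin\Sigma$, at most $2d$ for $v\in\Sigma$, and $d$ for $v=\infty$.
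\end{proof}

\begin{lem}\label{lem2.6}
Suppose that $n$ is as in Lemma \ref{lem2.2} and that the conclusion of Theorem \ref{thm2.1} fails for $K$. Then $n$ has at least $2^{\omega(n)}$ frames with $U_J\neq0$, where $\omega(n)$ is the number of prime factors of $n$.
\end{lem}

\begin{proof}
Let $G_S$ act on $W$ by $\Theta$. Shapiro's lemma gives a non-zero class in $H^1(G_S,V\otimes k)$ which is locally trivial on $\Sigma$ and vanishes on $\tau_w^2$ for $w\in S\setminus\Sigma$. Scale it to an element of the finitely generated torsion-free module $H^1(G_S,V)$ which is not divisible by $T$. Its reduction is a non-zero element of $U_J$ for the frame defined by $\Theta$. We may multiply $\theta$ by any homomorphism $G_S\to\{1,\rho^{2J}\}$ without changing $V_{2J}$, and there are at least $2^{\omega(n)}$ of these.
\end{proof}

Finally we describe the obstruction to lifting, which is a form of the Cassels--Tate pairing. Let $1\leq h<J$, and fix a cocycle $x\in\CS_1$. Let $\Lambda_h(x)$ be the set of $\tilde x\in Z^1(G_S,V_{h+1})$ which reduce to $x$ modulo $T$ and to an element of $\CS_h$ modulo $T^h$. For each $v\in S$ we can write $\tilde x|_{G_v}=x_v+T^hz_v$, with $x_v\in\CL_{v,h+1}$ and $z_v\in Z^1(G_v,V_1)$. For $y\in U_1^*$ put
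$$
B(\tilde x,y)=\sum_{v\in S}\langle z_v,y\rangle_v\in\BF_2 .
$$
Each term is independent of the choice of $x_v$, and is linear in $y$.

\begin{lem}\label{lem2.7}
\begin{enumerate}
\item If $x\in U_{h+1}$ and $y\in U_h^*$, then $\Lambda_h(x)$ is not empty and $B(\tilde x,y)=0$ for all $\tilde x\in\Lambda_h(x)$.
\item Put $A_h=|Z^1(G_S,V_1)|\,|\CS_{h-1}|$, and suppose that at most $2^d$ classes of $H^1(G_S,V_1^*)$ are locally trivial on $S$. If $\Lambda_h(x)$ is not empty, then $2^{-d}A_h\leq|\Lambda_h(x)|\leq A_h$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Lift $x$ to $x'\in\CS_{h+1}$ and $y$ to $y'\in\CS_h^*$. Write $\tilde x-x'=Tz$ with $z\in Z^1(G_S,V_h)$. Then $z|_{G_v}-T^{h-1}z_v\in\CL_{v,h}$. So $B(\tilde x,y)=\sum_v\langle z,y'\rangle_v$, which is zero by reciprocity.

(2) The set $\Lambda_h(x)$ is a torsor under the group of $z\in Z^1(G_S,V_h)$ whose reduction lies in $\CS_{h-1}$. The obstruction to lifting an element of $\CS_{h-1}$ to such a $z$ is a class in $H^2(G_S,V_1)$ which is locally trivial on $S$. By Poitou--Tate duality there are at most $2^d$ such classes.
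\end{proof}

\section{Boxes of discriminants}

From now on $J$ is fixed and $X$ tends to infinity. Put
$$
L=\log\log X,\qquad Y_0=\exp(L^4).
$$
The letter $c$ denotes a positive constant, which may depend on $J$ and may change from line to line. We begin with a standard use of high moments in the large sieve, in the manner of Linnik.

\begin{lem}\label{lem3.1}
For each $b\geq1$ there is $\eta>0$ such that the following holds for large $X$. Let $Y_0\leq Q,Y\leq4X$. Let $E$ be a number field of degree at most $b$ with $|d_E|\leq Q^b$, and let $|\beta_\fl|\leq1$ for the primes $\fl$ of $E$. Then fewer than $Q^{1/2}$ primitive Hecke characters $\psi$ of $E$, of finite order and with conductor of norm at most $Q^b$, satisfy
$$
\Big|\sum_{N\fl\leq Y}\beta_\fl\psi(\fl)\Big|>YY_0^{-\eta}.
$$
\end{lem}

\begin{proof}
Suppose that we have $\lceil Q^{1/2}\rceil$ such characters. For two distinct ones, Mellin inversion and the convexity bound give $\sum_\fn\psi(\fn)\overline{\psi'(\fn)}e^{-N\fn/Z}\ll_bZ^{1/2}Q^{O_b(1)}$. By duality there is $C=C(b)$ such that, for $Z\geq Q^C$,
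$$
\sum_\psi\Big|\sum_{N\fn\leq Z}a_\fn\psi(\fn)\Big|^2\ll_bZ(\log Z)^b\sum|a_\fn|^2 .
$$
Let $r$ be least with $Z=Y^r\geq Q^C$. Then $r\ll_b\log X=Y_0^{o(1)}$ and $Y_0^r\leq Q^{C+1}$. Apply the inequality to the $r$-th power of our sum, for which $\sum|a_\fn|^2\leq r!(bY)^r$. We obtain
$$
Q^{1/2}\ll_b(\log Z)^b(br)^rY_0^{2\eta r}\leq Y_0^{3\eta r}\leq Q^{3\eta(C+1)},
$$
which is false for small $\eta$.
\end{proof}

Cut $[Y_0,\infty)$ into consecutive intervals whose endpoints have ratio $1+1/(4L)$. Call an interval \emph{high} if it lies above $\exp(\sqrt{\log X})$. A \emph{box} $\CB$ is the set of all integers
$$
n=n_0w_1\cdots w_N,
$$
where $n_0$ is a fixed squarefree product of primes below $Y_0$, and $w_1,\dots,w_N$ run over the primes of $N$ given distinct intervals. We require that $\omega(n_0)\leq5\log L$, that $N\leq2L$, that at least $L/3$ of the intervals are high, and that $\CB$ contains an integer at most $X$. We call $1,\dots,N$ the \emph{indices} of the box.

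The boxes are disjoint and lie in $[1,2X]$. They contain all but $o(X)$ of the squarefree integers up to $X$. This follows from the Tur\'an--Kubilius inequality, together with the fact that only $O(X/\log Y_0)$ integers up to $X$ have two prime factors in one interval. By the prime number theorem, an interval with upper endpoint $Y$ contains $\gg Y/(L\log Y)$ primes.

Give each frame for $n$ the volume $2^{-\omega(n)}$.

\begin{lem}\label{lem3.2}
For large $X$, the frames for all $n\leq2X$ have total volume at most $2^{O(\log^2J)}X$.
\end{lem}

\begin{proof}
The character $(\chi_0\chi_1)\theta$ cuts out an imaginary quadratic field $K'$, which is one of $O(1)$ fields determined by $n$. Its discriminant is $O(X)$, and each $K'$ arises from $O(1)$ values of $n$. The dihedral part of $\theta$ is determined by its value at complex conjugation and by a character $G_{K',\Sigma}\to\BZ/4J$. By class field theory and genus theory there are at most $J^{O(1)}2^{\omega(n)}(4J)^{r_4}$ such characters, where $r_4$ is the $4$-rank of the class group of $K'$. There are $J^{O(1)}$ choices for the scalar part of $\theta$ and, by Lemma \ref{lem2.3}, for the $\CL_v$. Fouvry and Kl\"uners \cite{FK} proved that the mean of $2^{ir_4}$ over imaginary quadratic fields tends to the number of subspaces of $\BF_2^i$. This number is $2^{O(i^2)}$, and we take $2^i=4J$.
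\end{proof}

Let $H^1_\omega(M)$ be the group of classes in $H^1(G,M)$ which are trivial on every procyclic subgroup. They are inflated from the image of $G$ in $\mathrm{GL}(M)$. Note that $V_1=M\otimes(W/T)$ is a sum of two copies of $M$. Call a frame for $n\in\CB$ \emph{typical} if the following two conditions hold. Here $F_0$ is the field generated by $\sqrt{-1}$ and the splitting field of $M$.
\begin{itemize}
\item[(T1)] For each type and each conjugacy class of $\Gal(F_0/\BQ)$, at least $\sqrt L$ of the primes $w_i$ have that type and that Frobenius class.
\item[(T2)] If a class in $U_1$ is unramified at $w_1,\dots,w_N$, then both its components lie in $H^1_\omega(M)$. The same holds for $U_1^*$ and $M^*$.
\end{itemize}

\begin{lem}\label{lem3.3}
For all but $o(|\CB|)$ of the integers $n$ in a box $\CB$, every frame is typical. The estimate is uniform in $\CB$.
\end{lem}

\begin{proof}
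There are $L^{O(1)}$ classes $z$ in $H^1(G,M)$ or $H^1(G,M^*)$ which are unramified outside $\Sigma$ and $n_0$. Let $F_z/F_0$ be the extension cut out by $z$, and let $C$ be a conjugacy class of $\Gal(F_z/\BQ)$. Choose $n\in\CB$ at random. We claim that, outside an event of probability $O(e^{-cL})$, every frame has at least $\sqrt L$ primes $w_i$ of each type with Frobenius in $C$. This gives (T1), and it gives (T2) by Lemma \ref{lem2.4}(2).

The field $F_z$ has bounded degree, and its discriminant is at most $\exp(L^5)$. Its quadratic subfields lie in $F_0$, since $\Gal(F_z/F_0)$ is either zero or a non-trivial irreducible module. By Stark's theorem \cite{St}, an exceptional zero of its zeta function would be a zero of the zeta function of one of these finitely many fields. So the effective Chebotarev theorem \cite{LO} shows that a proportion $\gg1$ of the primes in each high interval have Frobenius in $C$. By Chernoff's bound, the set $I_C$ of indices with Frobenius in $C$ has at least $cL$ elements, outside an event of probability $O(e^{-cL})$.

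Let $t(i)$ be the type of $w_i$. As Dirichlet characters,
$$
\chi_t\theta=\chi'_t\prod_{t(i)=t}\Big(\frac{\cdot}{w_i}\Big),
$$
where $\chi'_t$ is unramified outside $\Sigma$ and $n_0$. There are $L^{O(1)}$ choices for $\chi'_0$ and $\chi'_1$, and we fix one. Since $\theta(\phi_w)$ commutes with $\theta(\tau_w)$, we have
\begin{equation}\label{3.1}
(\chi_{1-t(i)}\theta)(w_i)=1\qquad(1\leq i\leq N).
\end{equation}

Suppose first that the function $t$ is constant. Then \eqref{3.1} says that a non-trivial character of conductor at most $\exp(L^5)$ equals $1$ at every $w_i$. In a high interval this has probability at most $2/3$, because an exceptional zero can only reduce the number of split primes. So \eqref{3.1} has probability $O(e^{-cL})$.

Now fix a non-constant function $t$ and a set $I$ of indices. Expand the indicator function of \eqref{3.1} as $2^{-N}$ times a sum over subsets $I'$ of the indices. Unless $I'$ is empty or everything, there are $i\in I'$ and $i'\notin I'$ of different types. When the other primes are fixed, the term for $I'$, restricted to the event $I_C=I$, is the Legendre symbol $(w_i/w_{i'})$ times a function of $w_i$ times a function of $w_{i'}$. By Lemma \ref{lem3.1} its mean is $O(Y_0^{-c})$. So the probability that \eqref{3.1} holds and $I_C=I$ is at most
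$$
2^{1-N}\Pr(I_C=I)+O(Y_0^{-c}).
$$
If $|I|\geq cL$, then only $O(2^Ne^{-cL})$ functions $t$ take some value fewer than $\sqrt L$ times on $I$. Summing over these $t$ and over $I$ proves the claim.
\end{proof}

\section{Equidistribution of Frobenius elements}

Let $\CG_S$ be the Galois group over $\BQ$ of the maximal pro-$2$ extension of $F_0$ unramified outside $S$. All the homomorphisms $\theta$ and all the global cocycles above factor through $\CG_S$. Fix a finite set $\Gamma\subset G$ which topologically generates $\CG_\Sigma$, and which contains topological generators of $G_v$ for each $v\in\Sigma$.

The group $\CG_S$ is topologically generated by $\Gamma$ and the $\tau_w$ for $w\in S\setminus\Sigma$, however the $\tau_w$ are chosen. Indeed, the closed subgroup they generate maps onto $\CG_\Sigma$, and hence onto $\Gal(F_0/\BQ)$. So it contains every conjugate of every $\tau_w$ modulo the Frattini subgroup of the pro-$2$ group $\Ker(\CG_S\to\Gal(F_0/\BQ))$, and the assertion follows.

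We shall evaluate functions on $G$ which are not class functions. For this reason we replace each pair $(\tau_w,\phi_w)$ by its conjugate under an independent Haar random element of $G$. We speak of a \emph{marked prime}, and from now on all averages and volumes include the average over markings.

Fix a box and $m+1\geq2$ of its indices, which we renumber $0,\dots,m$. We freeze all the other marked primes of $S\setminus\Sigma$, and let $\bw=(w_0,\dots,w_m)$ vary. A \emph{pattern} consists of a finite ring $\CA$, a two-sided ideal $\fa$ with $\fa^{m+1}=0$, and prescribed values in $\CA^\times$ for
\begin{itemize}
\item $r(g)$, for $g\in\Gamma$;
\item $r(\tau_w)\in1+\fa$ and $r(\phi_w)$, for each frozen prime $w$;
\item $r(\tau_{w_i})=a_i\in1+\fa$, and the class of $r(\phi_{w_i})$ modulo $\fa^m$, for $0\leq i\leq m$.
\end{itemize}
We say that $\bw$ \emph{realizes} the pattern if there is a homomorphism $r=r_\bw:\CG_S\to\CA^\times$ with these values. It is then unique.

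\begin{prop}\label{prop4.1}
Consider a pattern with $2\CA=0$, and an additive map $\lambda:\CA\to\BF_2$. Suppose that there is a word $\gamma$ in the elements of $\Gamma$ and in $\tau_{w_0},\dots,\tau_{w_{m-1}}$ with the following properties.
\begin{enumerate}
\item It becomes trivial when any one of these $m$ letters is set equal to $1$.
\item We have $\lambda(r(\gamma)a)=\lambda(a)+1$ for all $a$ in the group generated by $r(\Gamma)$ and the $a_i$.
\end{enumerate}
Let $Z$ be the set of $\bw$ which realize this pattern and also every member of some collection of other patterns. Then
$$
\BE_\bw\,1_Z(\bw)(-1)^{\lambda(r_\bw(\phi_{w_m}))}\ll Y_0^{-c}.
$$
The constants depend only on $m$, $|\CA|$, $M$ and $\Sigma$, and not on the other patterns.
\end{prop}

\begin{proof}
Two tuples $\bw^0,\bw^1$ span a cube with vertices $\bw^\epsilon=(w_i^{\epsilon_i})_i$, for $\epsilon\in\{0,1\}^{m+1}$. We may always assume that all the primes involved are distinct, at a cost of $O(Y_0^{-c})$. Write $\tau_i^0$ and $\tau_i^1$ for the inertia generators at $w_i^0$ and $w_i^1$.

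\emph{Step 1: completion of cubes.} Take any pattern. Consider the free profinite group on $\Gamma$, the frozen $\tau_w$, and the $\tau_i^e$. Define a homomorphism $r_\epsilon$ on it by the prescribed values and by
$$
r_\epsilon(\tau_i^e)=1+1_{\epsilon_i=e}\,(a_i-1).
$$
Expand the value of $r_\epsilon$ on a word. An alternating sum over $s$ of the coordinates $\epsilon_i$ kills every term which does not involve all $s$ of them. Therefore
\begin{equation}\label{4.1}
\text{an alternating sum of $r_\epsilon(g)$ over $s$ coordinates lies in $\fa^s$.}
\end{equation}

Suppose that every vertex except $\mathbf1=(1,\dots,1)$ realizes the pattern. Then the corresponding $r_\epsilon$ factor through $\CG_{S'}$, where $S'$ consists of $\Sigma$, the frozen primes and the primes of the cube. By \eqref{4.1} with $s=m+1$, so does $r_{\mathbf1}$, and it has the prescribed values at the frozen $\phi_w$. It is unramified at each $w_i^0$. By \eqref{4.1} on the face $\epsilon_i=1$, it has the prescribed value at $\phi_{w_i^1}$ modulo $\fa^m$. Thus the last vertex realizes the pattern too. It follows that $Z$ contains the whole cube as soon as it contains all the vertices other than $\mathbf 1$.

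\emph{Step 2: the governing function.} We return to the pattern in the statement. Let $\epsilon$ now range over $\{0,1\}^m$, with $w_m$ held fixed, and put
$$
\Psi(g)=\sum_\epsilon\lambda(r_\epsilon(g)).
$$
Every term which survives in the expansion already has $m$ factors from $\fa$, and one more would kill it. So $\Psi$ does not change if we delete the letter $\tau_{w_m}$ and the frozen letters $\tau_w$. Hence $\Psi$ is a function on the free profinite group $\mathsf F$ on $\Gamma$ and the $\tau_i^e$ with $i<m$, and it depends only on the pattern.

Let $\mathbf u^0,\mathbf u^1$ be $m$-tuples of marked primes for the indices below $m$. Call this pair \emph{admissible} if $\Psi$ factors through the resulting surjection $\mathsf F\to\CG_{\Sigma\cup\mathbf u^0\cup\mathbf u^1}$. For a marked prime $\ell$ in the interval with index $m$, define
$$
\xi(\mathbf u^0,\mathbf u^1;\ell)=(-1)^{\Psi(\phi_\ell)}
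$$
if the pair is admissible, and $\xi=0$ otherwise. If $(\mathbf u^\epsilon,\ell)\in Z$ for all $\epsilon$, then $\Psi$ factors through the Galois group for all the primes concerned, and also through the deletion of letters. So the pair is admissible.

\emph{Step 3: box norms.} For a real function $f$ of $m+1$ variables, the box norm is defined by $\|f\|^{2^{m+1}}=\BE\prod_\epsilon f(\bw^\epsilon)$. Repeated use of the Cauchy--Schwarz inequality gives $|\BE f\prod_jf_j|\leq\|f\|$ whenever each $f_j$ is bounded by $1$ and omits one of the variables.

Let $f$ be the function averaged in the proposition, and write $\bw^e=(\mathbf u^e,\ell^e)$. By Steps 1 and 2,
$$
\prod_\epsilon f(\bw^\epsilon)=\xi(\mathbf u^0,\mathbf u^1;\ell^1)\;\xi(\mathbf u^0,\mathbf u^1;\ell^0)\prod_{\epsilon\neq\mathbf1}1_Z(\bw^\epsilon).
$$
For fixed $\bw^0$, every factor on the right except the first omits a coordinate of $\bw^1$. So it suffices to bound the average over $\mathbf u^0$ of
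$$
\|\xi(\mathbf u^0,\cdot\,;\cdot)\|^{2^{m+1}}=\BE_{\mathbf u^1,\mathbf u^2}\Big(\BE_\ell\prod_{\epsilon\in\{1,2\}^m}\xi(\mathbf u^0,\mathbf u^\epsilon;\ell)\Big)^2 .
$$
Add the $2^m$ functions $\Psi$ which occur in this product, regarded on the free group with $3m$ inertia letters. A vertex with some coordinate from $\mathbf u^0$ occurs an even number of times. So the sum is the function $\Psi$ for $(\mathbf u^1,\mathbf u^2)$. If all the pairs $(\mathbf u^0,\mathbf u^\epsilon)$ are admissible, it follows that $(\mathbf u^1,\mathbf u^2)$ is admissible and that the product equals $\xi(\mathbf u^1,\mathbf u^2;\ell)$. Otherwise the product is zero for all $\ell$. After renaming the tuples, we are reduced to proving that
\begin{equation}\label{4.2}
\BE_{\mathbf u^0,\mathbf u^1}\big|\BE_\ell\,\xi(\mathbf u^0,\mathbf u^1;\ell)\big|\ll Y_0^{-c}.
\end{equation}

\emph{Step 4: Hecke characters.} Let $\mathsf Q$ be the smallest quotient of $\mathsf F$ through which $\Psi$ factors. Its order is at most $|\CA|^{2^m}$. Among the indices below $m$, let $i$ be the one with the largest interval, and let $Q$ be the upper endpoint of that interval. Let $A\subset\mathsf Q$ be the normal closure of $\tau_i^1$.

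The group $A$ is abelian. Indeed, let $z$ be a commutator of two conjugates of $\tau_i^1$. Then $r_\epsilon(z)-1$ is zero if $\epsilon_i=0$, and otherwise it is a sum of terms with two factors $a_i-1$. Summing over the other $m-1$ coordinates gives $\sum_\epsilon r_\epsilon(g)(r_\epsilon(z)-1)r_\epsilon(g')\in\fa^{m+1}=0$ for all $g,g'$.

Write the word $\gamma$ in the letters $\tau_0^1,\dots,\tau_{m-1}^1$. By (1) its image lies in $A$, and $r_\epsilon(\gamma)=1$ for $\epsilon\neq\mathbf1$. By (2) we have $\Psi(\gamma g)=\Psi(g)+1$. So $(-1)^\Psi$ has sum zero on every coset $gA$.

Put $H=\langle g,A\rangle$. Restrict $(-1)^\Psi$ to $gA$, extend it by zero to $H$, and average it under conjugation by $A$. The result is a function on $H/[g,A]=H^{\mathrm{ab}}$ with sum zero on every coset of $A$. It is therefore a combination of linear characters $\psi$ of $H$ which are non-trivial on $A$. Consequently the average of $(-1)^\Psi$ under conjugation by $\mathsf Q$ is a combination, with bounded coefficients, of characters $\Ind_H^{\mathsf Q}\psi$ of this kind. This is the average produced by the marking of $\ell$.

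Fix all the coordinates of $\mathbf u^0$ and $\mathbf u^1$ except $w=w_i^1$. Each admissible choice of $w$ gives a surjection $G\to\mathsf Q$. The induced map to $\mathsf Q/A$ is unramified at $w$ and has fixed values on the remaining generators, so it does not depend on $w$. Hence the fixed field $E$ of $H$ does not depend on $w$ either. The character $\psi$ becomes a Hecke character of $E$. It is ramified above $w$, because $A$ is generated by inertia groups at $w$. Thus different primes $w$ give different Hecke characters. The degree of $E$ is bounded, and its discriminant and the norms of the conductors are at most a bounded power of $Q$.

Finally, $\Ind_H^{\mathsf Q}\psi(\phi_\ell)$ is the sum of $\psi(\fl)$ over the primes $\fl$ of $E$ of norm $\ell$. By Lemma \ref{lem3.1}, the inner average in \eqref{4.2} is $O(Y_0^{-c})$ for all but $O(Q^{1/2})$ primes $w$. This proves \eqref{4.2}.
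\end{proof}

\section{Vanishing of the Selmer groups}

Fix a box $\CB$. Call a quantity \emph{negligible} if it is $O_J(|\CB|Y_0^{-c})$. A sum of $2^{O_J(L^2)}$ such quantities is again negligible.

The \emph{record} of a frame consists of the $\CL_v$ for $v\in\Sigma$, and of the images in $\overline\DD\times\Gal(F_0/\BQ)$ of the elements of $\Gamma$ and of all $\tau_w,\phi_w$ with $w\in S\setminus\Sigma$. The record of a cocycle is the list of its values at the same elements. Two frames belong to the same \emph{$j$-cell} if they have the same record, and if their groups $Z^1(G_S,V_j)$, and likewise their groups $Z^1(G_S,V_j^*)$, have the same sets of records.

The possible records of cocycles form a vector space of dimension $O_J(L)$, so there are $2^{O_J(L^2)}$ cells. The $j$-cells refine the $(j-1)$-cells, since $Z^1(G_S,V_{j-1})$ is the $T^{j-1}$-torsion of $Z^1(G_S,V_j)$. Whether a cocycle satisfies the local conditions can be read from the records. So we may identify the spaces $U_j$ for all the frames in a $j$-cell, and likewise the $U_j^*$. The types, the ramification of each class, and typicality are constant on the cell.

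Let $x\in U_j$ and $y\in U_j^*$ be non-zero. We say that \emph{$x$ is linked to $y$ at level $j$} if there are distinct indices $i_0,\dots,i_{j+1}$, of alternating types, such that $y$ is unramified at $i_0,\dots,i_j$ and ramified at $i_{j+1}$, and one of the following holds.
\begin{itemize}
\item[(a)] $x$ is ramified at $i_0$.
\item[(b)] $x$ is unramified at every index, and its $\be_{1-t}$-component is non-zero, where $t$ is the type of $i_0$.
\end{itemize}
Put $j_0=\log_2(4J)$. We shall use the inequality $\dim H^1_\omega(M)\leq d/2$, and the same for $M^*$, which is part of Lemma \ref{lem5.3} below. By (T2) it shows that, for a typical frame, at most $2^d$ classes of $U_1$ or of $U_1^*$ are unramified at every index. In particular Lemma \ref{lem2.7}(2) applies.

\begin{prop}\label{prop5.1}
Let $\CC$ be a typical $j$-cell with $j_0\leq j\leq J-2$. Let $x\in U_j$ be linked at level $j$ to every non-zero element of a subspace $Y\subset U_j^*$. Put $\nu=0$ if $x$ is ramified at some index, and $\nu=1$ otherwise, and let $h=j+\nu$. Let $\CC'$ be the set of frames in $\CC$ with $x\in U_{h+1}$ and $Y\subset U_h^*$. Then, up to a negligible error,
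$$
\vol(\CC')\leq\frac{2^d}{2^d+|Y|-1}\,\vol(\CC).
$$
The same holds with $V$ and $V^*$ interchanged.
\end{prop}

\begin{proof}
Represent $x$ and the elements of $Y$ by cocycles with fixed records. We shall show that
\begin{equation}\label{5.1}
\int_\CC\ \sum_{\tilde x\in\Lambda_h(x)}(-1)^{B(\tilde x,y)}\quad\text{is negligible for }0\neq y\in Y.
\end{equation}
Grant this, and sum over all $y\in Y$. The resulting integrand is non-negative, and on $\CC'$ it equals $|Y||\Lambda_h(x)|$ by Lemma \ref{lem2.7}(1). Up to a negligible error we get
$$
(|Y|-1)\int_{\CC'}|\Lambda_h(x)|\leq\int_{\CC\setminus\CC'}|\Lambda_h(x)| .
$$
The number $A_h$ is constant on $\CC$, because $h-1\leq j$. So the proposition follows from Lemma \ref{lem2.7}(2).

To prove \eqref{5.1}, put $m=j+1$. Renumber the indices which link $x$ to $y$ as $0,\dots,m$, and freeze all the other marked primes.

\emph{Reduction to patterns.} Apply M\"obius inversion on the lattice of subspaces of records. It expresses the indicator function of $\CC$ as a signed sum of $2^{O_J(L^2)}$ indicator functions of the following conditions: the frame has the given record, and there exist cocycles in $V_j$ and $V_j^*$ with certain specified records, which include those of the cell. We further split the sum over $\tilde x$ according to the record of $\tilde x$, leaving out the coefficients of $T^h$ in $\tilde x(\phi_{w_i})$ for $0\leq i\leq m$.

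Each of the resulting conditions says that $\bw$ realizes a pattern. For $\Gal(F_0/\BQ)$ and the scalar part of $\theta$, use a group ring with $\fa=0$. For the dihedral part of $\theta$, use upper triangular matrices over $\BZ/4J$, with the dihedral group embedded as $\left(\begin{smallmatrix}\pm1&*\\0&1\end{smallmatrix}\right)$ and with $\fa=\left(\begin{smallmatrix}2*&*\\0&0\end{smallmatrix}\right)$. Here $\fa^m=0$, as $j\geq j_0$. Regard a cocycle $z$ in $V_s$ as the homomorphism $g\mapsto\left(\begin{smallmatrix}g&z(g)\\0&1\end{smallmatrix}\right)$, and take
$$
\CA=\begin{pmatrix}\End_\Omega V_s&V_s\\0&\BF_2\end{pmatrix},\qquad
\fa=\begin{pmatrix}T\End_\Omega V_s&T^eV_s\\0&0\end{pmatrix}.
$$
The two entries of $\fa^i$ are the multiples of $T^i$ and $T^{i-1+e}$. For the cocycles of the cell take $(s,e)=(j,0)$, so that $\fa^m=0$. For $\tilde x$ take $(s,e)=(h+1,\nu)$. This is permitted when $\nu=1$, because $x$ then vanishes on every $\tau_w$ by (T2). We have $\fa^{m+1}=0$, and reduction modulo $\fa^m$ forgets exactly the coefficient of $T^h$ in the value of $\tilde x$.

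\emph{The sign.} For $w\in S\setminus\Sigma$ the module $V_1$ is unramified, and the tame relation gives
$$
\langle z,y\rangle_w=\langle z(\phi_w),y(\tau_w)\rangle+\langle z(\tau_w),y(\phi_w)\rangle+\tfrac{w-1}2\langle z(\tau_w),y(\tau_w)\rangle .
$$
The record fixes $w$ modulo $4$, and by \eqref{2.2} we can take the local lifts $x_w$ to have fixed values at $\tau_w$ and $\phi_w$. Also $y(\tau_{w_i})=0$ for $i<m$. So, on the set where all our patterns are realized,
$$
B(\tilde x,y)=\text{constant}+\lambda(r(\phi_{w_m})).
$$
Here $r$ is the homomorphism attached to $\tilde x$, and $\lambda$ pairs the coefficient of $T^h$ in the upper right entry with $y(\tau_{w_m})$.

\emph{The word.} It remains to find a word as in Proposition \ref{prop4.1}. We may assume that the patterns are realized by some $\bw$. Write $\tau_i=\tau_{w_i}$, and let $t_i$ be its type. For a word $g$ in $\Gamma$, put
$$
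\gamma_g=[\tau_j,[\dots,[\tau_1,g\tau_0g^{-1}]\dots]].
$$
This has property (1). It is trivial in $\overline\DD\times\Gal(F_0/\BQ)$, since $\fa^m=0$ for those patterns. Thus $r(\gamma_g)$ is a translation by an element $T^hv_g$ with $v_g\in V_1$. Property (2) will hold if $\langle v_g,y(\tau_m)\rangle=1$.

Since $\fa^{m+1}=0$, the element $r(\gamma_g)-1$ is the iterated ring commutator of $a_j-1,\dots,a_1-1$ and $r(g\tau_0g^{-1})-1$. Let $u_i\in M\otimes\be_{t_i}$ be the reduction of $T^{-\nu}\tilde x(\tau_i)$. By \eqref{2.1}, the leading coefficients of $a_i-1$ are $(E_{t_i},u_i)$. Those of $r(g\tau_0g^{-1})-1$ are $(E_{t_0},u_0+z(g))$, where
$$
z(g)=(g-1)u_0+\nu E_{t_0}x(g).
$$
In a product of such matrices, only the last factor contributes its translation part. Only one monomial of the commutator ends with the factor involving $g$, and hence
$$
v_g=v_1+E_{t_j}\cdots E_{t_1}z(g).
$$

Now $z$ is a non-zero cocycle with values in $M\otimes\be_{t_0}$. In case (a) this is because $u_0\neq0$ and $M^G=0$. In case (b) it is because $E_{t_0}x$ is not a coboundary. The values of a cocycle span a submodule, so those of $z$ span $M\otimes\be_{t_0}$. As the types alternate, $E_{t_j}\cdots E_{t_1}$ maps this space onto $M\otimes\be_{t_j}$. The vector $y(\tau_m)$ is a non-zero element of $M^*\otimes\be_{1-t_j}$, so it is not orthogonal to $M\otimes\be_{t_j}$. Therefore $\langle v_g,y(\tau_m)\rangle$ is not constant in $g$, and it takes the value $1$. Proposition \ref{prop4.1} now gives \eqref{5.1}.

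By Lemma \ref{lem2.4}, everything we have used is symmetric in $V$ and $V^*$.
\end{proof}

The dimension of $U_1$ need not be bounded as $X$ grows. We first show that a few steps remove this difficulty. Let $\vol(\CB)$ be the volume of all the frames for integers in $\CB$.

\begin{lem}\label{lem5.2}
The typical frames with $\dim U_{j_0+3}>\sqrt J$ have volume at most $2^{O(\log J)-\sqrt J}\vol(\CB)$, up to a negligible error.
\end{lem}

\begin{proof}
Call a class \emph{mixed} if it is ramified at indices of both types. Let $\CC$ be a typical $j$-cell, and let $x\in U_j$ be mixed. Choose $j+1$ indices of each type, including one of each type at which $x$ is ramified. In the space of $y\in U_j^*$ unramified at all the chosen indices, let $Y$ be a complement to the classes unramified at every index. Then $\dim Y\geq\dim U_j^*-(2j+3)d$, and $x$ is linked to every non-zero element of $Y$. By Proposition \ref{prop5.1} and Lemma \ref{lem2.5}, the integral over $\CC$ of the number of mixed classes in $U_{j+1}$ is at most $2^{O(j)}\vol(\CC)$, up to a negligible error. The same holds for $U^*_{j+1}$.

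If a space contains a mixed class, then at least a quarter of its elements are mixed, since the others lie in two proper subspaces. Take $j=j_0$ and apply Markov's inequality. We see that it remains to treat the frames for which $U_{j_0+1}$ is ramified only at indices of one type $t$, and $U^*_{j_0+1}$ only at indices of one type $t^*$.

For these, choose $j\in\{j_0+1,j_0+2\}$ with $t^*\equiv t+j+1\bmod2$. The argument above now applies to every $x\in U_j$ which is ramified at some index. There are at most $2^d$ other classes. So the integral of $|U_{j+1}|$ over each such $j$-cell $\CC$ is at most $2^{O(j)}\vol(\CC)$, up to a negligible error. Markov's inequality completes the proof.
\end{proof}

To remove the last classes we shall use the excess $d$ in Lemma \ref{lem2.5}. The next lemma shows that it is just large enough.

\begin{lem}\label{lem5.3}
Let $P$ be a non-trivial irreducible finite $\BF_2[G]$-module. There is $g\in G$ with $\dim P^g+\dim H^1_\omega(P)\leq\frac12\dim P$.
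\end{lem}

\begin{proof}
Let $\overline G$ be the image of $G$ in $\mathrm{GL}(P)$, and let $A$ be a minimal normal subgroup of $\overline G$. Then $P^A=0$, so $H^1_\omega(P)$ injects into $H^1(A,P)$. Guralnick and Malle \cite{GM} proved that every non-trivial irreducible linear group has an element whose fixed space has at most a third of the dimension. This settles the case $H^1(A,P)=0$.

Suppose that $H^1(A,P)\neq0$. If $A$ were abelian it would have odd order. So $A$ is a product of isomorphic non-abelian simple groups $A_i$. By Clifford's theorem, $P$ is a direct sum of conjugate irreducible $A$-modules $P'$, and so each has $H^1(A,P')\neq0$. If $A_1$ acts non-trivially on $P'$, then $H^1(A,P')=H^1(A_1,P')^{A/A_1}$. As an $A_2$-module, $H^1(A_1,P')$ is a subquotient of a sum of copies of $P'$. If $A_2$ also acted non-trivially on $P'$, this subquotient would have no invariants. Hence exactly one factor acts on each $P'$. It follows that a diagonal simple subgroup $A'\subset A$ satisfies $P^{A'}=0$ and $H^1(A,P)\cong H^1(A',P)$.

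By \cite{MSW}, every finite non-abelian simple group is generated by an involution $s$ and one further element $g$. A cocycle on $A'$ whose class is trivial on $\langle s\rangle$ and $\langle g\rangle$ is determined by two values, which lie in $(s-1)P$ and $(g-1)P$. The coboundaries have dimension $\dim P$, and $(s-1)^2=0$. Therefore
$$
\dim H^1_\omega(P)+\dim P\leq\tfrac12\dim P+(\dim P-\dim P^g).\qedhere
$$
\end{proof}

\begin{lem}\label{lem5.4}
Let $\CC$ be a typical $j$-cell with $j_0\leq j\leq J-3$ and $0<\dim U_j\leq\sqrt J$. The frames in $\CC$ with $U_{j+3}=U_j$ have volume at most $\frac{2^d}{2^d+1}\vol(\CC)$, up to a negligible error.
\end{lem}

\begin{proof}
Take $g$ from Lemma \ref{lem5.3} with $P=M^*$. Each index $i$ gives a linear map $U_j\oplus U_j^*\to V_1\oplus V_1^*$, namely evaluation at $\tau_{w_i}$. The number of possible maps is bounded in terms of $J$. By (T1), for each type we can find $J$ indices which give the same map and have Frobenius conjugate to $g$ in $\Gal(F_0/\BQ)$. Let $I$ be the set of these $2J$ indices.

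By Lemmas \ref{lem2.4}(2) and \ref{lem2.5}, the classes of $U_j^*$ unramified on $I$ form a space of dimension at least
$$
d+1-2\dim(M^*)^g>2\dim H^1_\omega(M^*).
$$
By (T2) one of them, say $y_0$, is ramified at some index.

Take a non-zero $x\in U_j$. We choose an ordered pair of classes as follows.
\begin{itemize}
\item If $x$ is ramified at some index of $I$, or at no index, choose $(x,y_0)$.
\item Otherwise $x$ is unramified on $I$ and ramified at some index $i$. As $\dim U_j^*>d$, there is a non-zero $y\in U_j^*$ unramified at $i$. If $y$ is ramified at some index of $I$, or at no index, choose $(y,x)$.
\item In the remaining case $y$ is unramified on $I\cup\{i\}$ and ramified at some other index. Choose $(x,y)$.
\end{itemize}
In each case the types of the two ends of the required chain are prescribed, and its intermediate indices can be taken from $I$. Thus the first class is linked to the second either at level $j$, or at level $j+1$ on every $(j+1)$-cell in $\CC$ with $U_{j+1}=U_j$. Apply Proposition \ref{prop5.1} to $\CC$, or to these smaller cells, with $Y$ spanned by the second class. If $U_{j+3}=U_j$, then $U^*_{j+3}=U^*_j$ by Lemma \ref{lem2.5}, so the frame lies in the corresponding set $\CC'$.
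\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.1}]
For large $J$, the range from $j_0+3$ to $J$ contains $J/4$ consecutive blocks of length three. Suppose that a typical frame has $\dim U_{j_0+3}\leq\sqrt J$ and $U_J\neq0$. Then $U_j$ decreases in at most $\sqrt J$ of the blocks, and there are at most $J^{\sqrt J}$ possibilities for the set of such blocks. Apply Lemma \ref{lem5.4} to each of the other blocks in turn, and add the bound of Lemma \ref{lem5.2}. We find that the typical frames in $\CB$ with $U_J\neq0$ have volume at most $\varepsilon_J\vol(\CB)$, up to a negligible error, where
$$
\varepsilon_J=2^{O(\log J)-\sqrt J}+J^{\sqrt J}\Big(\frac{2^d}{2^d+1}\Big)^{J/4-\sqrt J}.
$$

Sum this over the boxes. All but $o(X)$ of the squarefree $n\leq X$ lie in a box, satisfy the hypothesis of Lemma \ref{lem2.2}, and have only typical frames, by Lemma \ref{lem3.3}. If the theorem fails for such an $n$, then its frames with $U_J\neq0$ have volume at least $1$, by Lemma \ref{lem2.6}. By Lemma \ref{lem3.2}, the number of exceptional $n\leq X$ is therefore at most
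$$
2^{O(\log^2J)}\varepsilon_JX+o(X).
$$
The coefficient of $X$ tends to zero as $J\to\infty$, and the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm1.1}, Corollary \ref{cor1.2} and Theorem \ref{thm1.3}}

Let $\kappa$ define a $\BZ_2$-extension $K'_\infty/K$ in which no finite prime above $\Sigma$ splits completely. Let $E$ be a finite extension of $K$, and put $E_\infty=EK'_\infty$.

\begin{lem}\label{lem6.1}
The functor $N\mapsto R(E,N\otimes k(\kappa))$ on finite $\BF_2[G_{E,\Sigma}]$-modules is left exact. It vanishes on $N=\BF_2$ if and only if $\mu(E_\infty/E)=0$.
\end{lem}

\begin{proof}
The module $N\otimes k(\kappa)$ has no invariants under the decomposition group of a finite prime above $\Sigma$, and $E$ has no real places. So the first assertion follows from the long exact sequences of cohomology.

An open subgroup of $\Delta=\Gal(E_\infty/E)$ has no cohomology with coefficients in $k(\kappa)$. Hence inflation and restriction give $R(E,k(\kappa))=\Hom_\Delta(X_\Sigma,k(\kappa))$. Here $X_\Sigma$ is the Galois group of the maximal unramified abelian pro-$2$ extension of $E_\infty$ in which the primes above $\Sigma$ split completely. This group of homomorphisms is zero exactly when $X_\Sigma/2$ is torsion over $\BF_2[[\Delta]]$, that is, finite. There are only finitely many finite primes of $E_\infty$ above $\Sigma$. So $X_\Sigma$ is the quotient of the unramified Iwasawa module by a finitely generated $\BZ_2$-module, and the second assertion follows.
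\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
Let $\Sigma$ consist of $\infty$ and the primes dividing $2d_F$, and put $N=\Ind_F^\BQ\BF_2$. Almost all $K$ are not contained in $F$ and satisfy Theorem \ref{thm2.1} for every non-trivial composition factor of $N$. For such $K$, Shapiro's lemma gives $R(K,N\otimes k(\kappa))=R(FK,k(\kappa))$. The trivial module is a submodule of $N$. So left exactness shows that this group vanishes if and only if $R(K,k(\kappa))$ does. Now apply the second assertion of Lemma \ref{lem6.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
No finite prime splits completely in $K_\infty$. Also $\sqrt2\notin K_\infty$, because both primes above $2$ ramify in $K(\sqrt2)$. Finally $\mu(K_\infty/K)=0$. Indeed, by \cite{OV} and \cite{CM}, even the maximal abelian pro-$2$ extension of $K_\infty$ unramified outside $\fp$ has a Galois group which is finitely generated over $\BZ_2$. So Theorem \ref{thm1.3} gives the result.
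\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1.2}]
Let $F'$ be the splitting field of $\CW[2]$ over $F$. Take any $K$ for which Theorem \ref{thm1.1} holds for $F'$. Put $E=FK$, and let $\kappa$ now be a surjection $G_E\to\BZ_2$ defining $F_\infty$. Let $N$ be $\CW[2]$ or its dual. Then $N$ embeds in a sum of copies of $\Ind_{F'K}^E\BF_2$. By Lemma \ref{lem6.1} and Shapiro's lemma, $R(E,N\otimes k(\kappa))=0$.

It follows that $R(F_\infty,N)=R(E,N\otimes(k/\Omega)(\kappa))$ is a cofinitely generated $\Omega$-module of corank zero, and hence is finite. The map $H^1(\cdot,\CW[2])\to H^1(\cdot,\CW)[2]$ is surjective with finite kernel, both globally and at each of the finitely many finite primes of $F_\infty$ above $\Sigma$. So $R(F_\infty,\CW)[2]$ is finite, and Nakayama's lemma gives the second assertion of the corollary.

Similarly, $R(E,N\otimes\Omega(\kappa))$ is a torsion module. The torsion submodule of $H^1(G_{E,\Sigma},N\otimes\Omega(\kappa))$ is $H^0(E,N\otimes(k/\Omega)(\kappa))$, which injects into its local analogue at any prime above $2$. Therefore $R(E,N\otimes\Omega(\kappa))=0$. The local groups $H^2$ over $F_\infty$ vanish, so Poitou--Tate duality gives $H^2(G_{F_\infty,\Sigma},\CW[2])=0$. Thus the $2$-primary group $H^2(G_{F_\infty,\Sigma},\CW)$ has no element of order $2$, and it is zero.
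\end{proof}

\begin{thebibliography}{99}

\bibitem{Bl} A. Bleybel, \emph{Varying-prime rigidity for $p$-adic exponentials and abelian formal groups}, arXiv:2612.39936.

\bibitem{CKL} J. Choi, Y. Kezuka, Y. Li, \emph{Analogues of Iwasawa's $\mu=0$ conjecture and the weak Leopoldt conjecture for a non-cyclotomic $\BZ_2$-extension}, Asian J. Math. 23 (2019); arXiv:1711.01697.

\bibitem{CS} J. Coates, R. Sujatha, \emph{Fine Selmer groups of elliptic curves over $p$-adic Lie extensions}, Math. Ann. 331 (2005).

\bibitem{CM} V. Cri\c{s}an, K. M\"uller, \emph{The vanishing of the $\mu$-invariant for split prime $\BZ_p$-extensions over imaginary quadratic fields}, Asian J. Math. 24 (2020).

\bibitem{FK} \'E. Fouvry, J. Kl\"uners, \emph{On the $4$-rank of class groups of quadratic number fields}, Invent. Math. 167 (2007).

\bibitem{Gi} R. Gillard, \emph{Fonctions $L$ $p$-adiques des corps quadratiques imaginaires et de leurs extensions ab\'eliennes}, J. Reine Angew. Math. 358 (1985).

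\bibitem{Go} W. T. Gowers, \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. 166 (2007).

\bibitem{GM} R. Guralnick, G. Malle, \emph{Products of conjugacy classes and fixed point spaces}, J. Amer. Math. Soc. 25 (2012).

\bibitem{HK} B. Host, B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005).

\bibitem{Iw} K. Iwasawa, \emph{On the $\mu$-invariants of $\BZ_\ell$-extensions}, in: Number theory, algebraic geometry and commutative algebra, Kinokuniya, 1973.

\bibitem{LO} J. Lagarias, A. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic number fields, Academic Press, 1977.

\bibitem{MSW} G. Malle, J. Saxl, T. Weigel, \emph{Generation of classical groups}, Geom. Dedicata 49 (1994).

\bibitem{MR} B. Mazur, K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).

\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

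\bibitem{OV} H. Oukhaba, S. Vigui\'e, \emph{On the $\mu$-invariant of Katz $p$-adic $L$-functions attached to imaginary quadratic fields}, Forum Math. 28 (2016); arXiv:1311.3565.

\bibitem{Sch} L. Schneps, \emph{On the $\mu$-invariant of $p$-adic $L$-functions attached to elliptic curves with complex multiplication}, J. Number Theory 25 (1987).

\bibitem{Si} W. Sinnott, \emph{On the $\mu$-invariant of the $\Gamma$-transform of a rational function}, Invent. Math. 75 (1984).

\bibitem{Sm1} A. Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem{Sm2} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.

\bibitem{St} H. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974).

\end{thebibliography}

\end{document}
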